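\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\rind}{r_{\mathrm{ind}}}
\newcommand{\PR}{\mathbf P}
\newcommand{\EX}{\mathbf E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Induced and ordinary Ramsey numbers of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $k$-uniform hypergraph on $t$ vertices with $q$-color Ramsey number $R$. We show that its induced Ramsey number is at most $R^{2k-1}$ times a factor that is exponential in a polynomial of $t$. In particular, it is polynomial in $R$ for dense $F$, and it is always polynomial in the Ramsey number of $K_t^{(k)}$. We also show that $\log\rind(F;q)=(\log R)^{1+o(1)}$ for every $F$, however sparse, uniformly in $q$. The proofs use entropy in place of hypergraph containers.
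\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a $k$-uniform hypergraph, or $k$-graph. Its \emph{Ramsey number} $r(F;q)$ is the least $n$ such that, however the edges of the complete $k$-graph $K_n^{(k)}$ receive $q$ colors, some color class contains $F$. Its \emph{induced Ramsey number} $\rind(F;q)$ is the least order of a $k$-graph $G$ such that, however the edges of $G$ receive $q$ colors, some monochromatic copy of $F$ spans no further edges of $G$. Clearly $r(F;q)\le\rind(F;q)$. We ask how much larger the second number can be.

Finiteness of $\rind(F;q)$ is due to Deuber~\cite{D}, Erd\H os, Hajnal, and P\'osa~\cite{EHP}, and R\"odl~\cite{R} for graphs, and to Abramson and Harrington~\cite{AH} and Ne\v set\v ril and R\"odl~\cite{NR} for hypergraphs. For graphs on $t$ vertices, Erd\H os conjectured that $\rind(F;2)\le 2^{O(t)}$. After progress in~\cite{KPR,CFS}, this was settled by Arag\~ao, Campos, Dahia, Filipe, and Marciano~\cite{ACDFM}, who showed that $\rind(F;q)\le q^{O(qt)}$. Nenadov~\cite{N} has since given another proof for two colors, which also covers the off-diagonal case.

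For $k\ge3$, the best general bound we know of is that of Conlon, Dellamonica, La~Fleur, R\"odl, and Schacht~\cite{CDLRS}. If $F$ has $t$ vertices and $\ell$ edges and $R=r(F;q)$, it states that
\begin{equation}\label{eq:old}
\rind(F;q)\le 2^{O(k\ell^3\log(qt\ell))}R^{O(k\ell^2+t\ell)}.
\end{equation}
For $k=2$, Balogh and Samotij~\cite{BS} obtained $\rind(F;q)\le(10t^2q\,r(K_t;q))^{7t}$. In both comparisons the exponent of the Ramsey number grows with $F$. Our first result removes this dependence.

Throughout, $k,q\ge2$ and logarithms are to base $2$. We assume that $F$ has at least two edges, since otherwise both Ramsey numbers equal $t$. Put
\[
d=\max_{\emptyset\ne J\subset V(F)}\frac{e(F[J])}{|J|}\qquad\text{and}\qquad \rho=\frac{dt}{\binom tk}.
\]
Then $1/k\le d\le\ell/k$, and $\rho$ lies between the edge density of $F$ and $1$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every $k$-graph $F$ on $t$ vertices with $R=r(F;q)$ satisfies
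\[
\rind(F;q)\le t^{Ck}(q/\rho)^{Ckd}\,R^{2k-1}.
\]
\end{theorem}

The factor in front of $R^{2k-1}$ is at most $2^{O(k\ell\log(qt))}$, so both factors in~\eqref{eq:old} are improved. This factor can often be absorbed into a power of $R$, because
\begin{equation}\label{eq:basic}
t\le R,\qquad q\le R^k,\qquad q^d\le R^2.
\end{equation}
The second inequality holds since $K_R^{(k)}$ cannot be colored with all edges distinct. For the third, let $J$ attain the maximum defining $d$. A random coloring shows that $R^{|J|}q^{1-d|J|}\ge1$, whence $q^d\le Rq^{1/k}$.

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that every $k$-graph $F$ on $t$ vertices satisfies
\[
\rind(F;q)\le r(F;q)^{Ck\log(2/\rho)}\qquad\text{and}\qquad \rind(F;q)\le r(K_t^{(k)};q)^{Ck}.
\]
\end{corollary}

The first bound is immediate from~\eqref{eq:basic}. For the second, let $m=\binom tk/t$. Then $(q/\rho)^d\le q^m\rho^{-\rho m}\le q^{2m}$, and we apply~\eqref{eq:basic} to $K_t^{(k)}$. The second bound is the analogue of Erd\H os's conjecture in every uniformity, and it is sharp up to the constant in the exponent. It holds although the order of $\log r(K_t^{(k)};q)$ is unknown for $k\ge3$. For $k=2$ it gives a short proof of the bound $q^{O(qt)}$ from~\cite{ACDFM}.

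One would like to have $\rind(F;q)\le R^{C_k}$ for all $F$. We do not prove this, but our second result comes close.

\begin{theorem}\label{thm:sparse}
For every $k$ there is a constant $C_k$ such that every $k$-graph $F$ with $R=r(F;q)$ satisfies
\[
\rind(F;q)\le R^{\gamma},\qquad\text{where}\quad \gamma=\exp\exp\Bigl(C_k\sqrt{\log\log(d+4)}\Bigr).
\]
In particular, $\log\rind(F;q)=(\log R)^{1+o(1)}$ as $R\to\infty$, uniformly in $F$ and $q$.
\end{theorem}

The last assertion follows because $\gamma=d^{o(1)}$ as $d\to\infty$ and $d\le2\log R$.

As in~\cite{CDLRS}, the host in Theorem~\ref{thm:main} is a binomial random hypergraph, and Ramsey's theorem is applied to random small subsets. We replace containers by the pinning argument of Montanari~\cite{M} and Raghavendra and Tan~\cite{RT}, which also underlies information-theoretic de~Finetti theorems~\cite{BGK}. Theorem~\ref{thm:sparse} combines entropy regularity, in the spirit of Tao~\cite{T}, with the locally decodable codes of Yekhanin~\cite{Y} and Efremenko~\cite{E}. Our use of these codes is inspired by the protocols of Liu, Vaikuntanathan, and Wee~\cite{LVW} for conditional disclosure of secrets.

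We write $H$, $I$, and $D$ for entropy, mutual information, and relative entropy, and refer to~\cite{CT} for their basic properties. The \emph{distance} between two random variables is the total variation distance between their laws. By Pinsker's inequality, it is at most the square root of the relative entropy.

\section{Proof of Theorem~\ref{thm:main}}

Fix the parameters
\[
p=\frac\rho2,\quad \theta=\Bigl(\frac{18q}\rho\Bigr)^d,\quad N=\lceil4tR\theta\rceil,\quad \beta=\frac{(4R)^{1-k}}8,\quad \Lambda=\frac R{10t^3\theta}.
\]
We encode a colored $k$-graph by an array $(X_e)$ indexed by $k$-sets, where $X_e\in[q]$ is the color of an edge $e$ and $X_e=0$ for a non-edge. An induced monochromatic copy of $F$ is called \emph{good}. A random entry $X_e$ is \emph{balanced} if $p/2\le\PR(X_e\ne0)\le3p/2$. We begin with arrays whose entries are independent.

\begin{lemma}\label{lm:indep}
Let $X_e$, for $e\in\binom{[N]}k$, be independent, and suppose that at most a $\beta$-fraction of them are unbalanced. Then the probability that there is no good copy is at most $e^{-\Lambda}$.
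\end{lemma}

\begin{proof}
For each balanced $e$, choose a color $c(e)$ with $\PR(X_e=c(e))\ge p/2q$. A uniformly random $4R$-subset of $[N]$ contains at most $R$ unbalanced $k$-sets with probability at least $1/2$. Sample such a subset conditioned on this event, and delete a vertex from each unbalanced $k$-set in it. At least $3R$ vertices remain. Among them we can greedily find at least $2R/t$ vertex-disjoint copies of $F$ that are monochromatic under $c$. Let $\mathbf A$ be one of these, chosen uniformly. For every nonempty $J\subset[N]$,
\begin{equation}\label{eq:spread}
\PR\bigl(J\subset V(\mathbf A)\bigr)\le\frac tR\Bigl(\frac{4R}N\Bigr)^{|J|}.
\end{equation}

For a possible value $A$ of $\mathbf A$, let $E_A$ be the event that $X_e=c(e)$ on the edges of $A$ and $X_e=0$ on the other $k$-subsets of $V(A)$. A set $J\subset V(A)$ contains at most $d|J|$ edges of $A$ and at most $d|J|/\rho$ $k$-sets in all. Since $1-3p/2\ge e^{-3p}$, the requirements of $E_A$ inside $J$ are met with probability at least
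\[
(p/2q)^{d|J|}e^{-3pd|J|/\rho}\ge\theta^{-|J|}.
\]
Hence $\PR(E_A\cap E_B)\le\theta^{|V(A)\cap V(B)|}\PR(E_A)\PR(E_B)$.

Put $w_A=\PR(\mathbf A=A)\mathbf 1_{E_A}/\PR(E_A)$. Let $\Delta$ be the sum of $w_Aw_B$ over all ordered pairs of copies that share a vertex, including $A=B$. Then $\EX\sum_Aw_A=1$ and, by~\eqref{eq:spread},
\[
\EX\Delta\le\frac tR\sum_{j\ge1}\binom tj\Bigl(\frac{4R\theta}N\Bigr)^j\le\frac{2t}R.
\]
Let $\nu$ be the largest number of vertex-disjoint good copies. The Motzkin--Straus inequality~\cite{MS}, applied to the intersection graph of the copies with $w_A>0$, gives $(\sum_Aw_A)^2\le\nu\Delta$. By Cauchy--Schwarz, $1\le\EX\nu\cdot\EX\Delta$, so $\EX\nu\ge R/2t$.

Finally, group the $k$-sets by their largest vertex. Changing the entries in one group changes $\nu$ by at most one. The bounded differences inequality therefore gives $\PR(\nu=0)\le\exp(-R^2/2t^2N)\le e^{-\Lambda}$.
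\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=\log(q+1)$, $K=\lceil4LN^k/\Lambda\rceil$, and $n=\lceil48kLKN/p\beta\rceil$. For an absolute constant $C_0$,
\[
n\le C_0^k\,t^{k+4}\theta^{k+2}L^2\rho^{-1}R^{2k-1}.
\]
This has the required form, since $\theta\le(q/\rho)^{6d}$ and $L^2/\rho\le(q/\rho)^{2kd}$.

Suppose that every $k$-graph on $[n]$ has a coloring with no good copy, and fix one for each. Take the binomial random $k$-graph $\mathbb G^{(k)}(n,p)$ with this coloring and permute its vertices uniformly at random. The law of the resulting array $(X_e)$ is invariant under permutations of $[n]$. Moreover, the indicators $\mathbf 1[X_e\ne0]$ are independent with mean~$p$.

Let $Y_u$ consist of the entries $X_e$ for which $e$ meets $[u]$, and let $h(u)=H(X_e\mid Y_u)$ for $e$ disjoint from $[u]$. By symmetry, $h(u)$ does not depend on $e$. As $h$ is non-increasing with values in $[0,L]$, there is $u\le(K-1)N$ with $h(u)-h(u+N)\le L/K$. Write $Y=Y_u$ and $S=[u+N]\setminus[u]$. Let $P_Y$ be the conditional law of $X_S=(X_e)_{e\subset S}$ given $Y$, and let $Q_Y$ be the product of its marginals.

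\begin{claim}\label{cl:product}
$\EX D(P_Y\|Q_Y)\le\Lambda/4$.
\end{claim}

\begin{proof}
Fix $e\subset S$. All other $k$-subsets of $S$, and all $k$-sets meeting $[u]$, meet the set $[u+N]\setminus e$. By symmetry, the entropy of $X_e$ given all these entries is at least $h(u+N)$. The chain rule gives
\[
\EX D(P_Y\|Q_Y)=\sum_{e\subset S}H(X_e\mid Y)-H(X_S\mid Y)\le N^k\bigl(h(u)-h(u+N)\bigr)\le\frac\Lambda4.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:balanced}
With probability at least $1/2$, at most a $\beta$-fraction of the marginals of $P_Y$ are unbalanced.
\end{claim}

\begin{proof}
For $e$ disjoint from $[u]$, symmetry and the independence of the indicators give
\[
\binom{n-u}k I\bigl(\mathbf 1[X_e\ne0];Y\bigr)\le H(Y)\le\frac{ku}n\binom nkL.
\]
Since $\binom{n-u}k\ge(1-ku/n)\binom nk\ge\frac12\binom nk$, the mutual information is at most $2kuL/n$. A Bernoulli law with mean outside $[p/2,3p/2]$ has relative entropy at least $p/12$ with respect to the one with mean $p$. So each marginal is unbalanced with probability at most $24kuL/pn\le\beta/2$, and Markov's inequality applies.
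\end{proof}

The law $P_Y$ is supported on arrays with no good copy. Whenever the event of Claim~\ref{cl:balanced} holds, Lemma~\ref{lm:indep} shows that these arrays have $Q_Y$-measure at most $e^{-\Lambda}$, so $D(P_Y\|Q_Y)\ge\Lambda$. Thus $\EX D(P_Y\|Q_Y)\ge\Lambda/2$, contradicting Claim~\ref{cl:product}.
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}

For sparse $F$ the host will depend on $F$. We give the vertices of $F$ random labels that are almost uniform on each edge but lie in a fixed sparse set on each non-edge. We then show that no coloring of a suitable host can distinguish such labels from independent ones.

In this section $\gamma_0$ and $\gamma_1$ denote quantities of the form $\exp\exp(C\sqrt{\log\log(d+4)})$, where $C$ depends only on $k$. Every nonempty induced subgraph of $F$ has a vertex of degree at most $kd$. We may therefore order $V(F)$ so that each vertex is last in at most $kd$ edges. For a family $(W_v)$ and an ordered set $e$, write $W_e=(W_v)_{v\in e}$. The first step separates edges from non-edges by a small amount of entropy.

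\begin{lemma}\label{lm:gap}
There are a number $\Theta\in[0,\gamma_0]$, a random variable $\pi$, and random variables $(W_v)_{v\in V(F)}$ with the following properties. The $W_v$ are functions of $\pi$ and of an independent variable that is uniform on a set of size at most $2^{\gamma_0}$. For every $k$-set $e\subset V(F)$,
\[
H(W_e\mid\pi)\ge\Theta+1/\gamma_0\ \text{ if }e\in E(F),\qquad H(W_e\mid\pi)\le\Theta\ \text{ otherwise}.
\]
\end{lemma}

We prepare for the proof with two computations. The first is the identity behind Efremenko's codes~\cite{E}, which goes back to~\cite{BBR,G}. Let $b=\lceil\log(4k^2d)\rceil$ and $\nu=\lceil\sqrt{\log b}\,\rceil$. Let $p_1,\dots,p_\nu$ be the first $\nu$ odd primes, and let $Q_j$ be the least power of $p_j$ exceeding $b^{1/\nu}$. If $x,y\in\{0,1\}^b$ have Hamming distance $w$, then $x=y$ if and only if every $Q_j$ divides $w$.

The sum $\sum_{i<Q_j}(-1)^i\binom wi$ equals $1$ for $w=0$ and $\binom{w-1}{Q_j-1}$ for $w\ge1$. By Lucas's theorem, it is congruent to $\mathbf 1[Q_j\mid w]$ modulo $p_j$. For fixed $x$ it is an integer polynomial of degree less than $Q_j$ in the bits of $y$. Listing coefficients and monomials gives vectors $\alpha_j(x),\beta_j(y)\in\FF_{p_j}^{h_j}$, with $h_j\le(b+1)^{Q_j}$, such that $\langle\alpha_j(x),\beta_j(y)\rangle=\mathbf 1[Q_j\mid w]$.

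Let $\Gamma=\prod_j\FF_{p_j}^{h_j}$. For $S\subset[\nu]$, let $\alpha(x,S)\in\Gamma$ have $j$th component $\alpha_j(x)$ if $j\in S$ and $0$ otherwise. Take a finite field $\mathbb K$ of characteristic $2$ containing an element $\omega_j$ of order $p_j$ for each $j$. For $g=(g^{(j)})_j\in\Gamma$, put $\chi_y(g)=\prod_j\omega_j^{\langle g^{(j)},\beta_j(y)\rangle}$. Then
\begin{equation}\label{eq:code}
\sum_{S\subset[\nu]}\chi_y\bigl(g+\alpha(x,S)\bigr)=\chi_y(g)\prod_j\bigl(1+\omega_j^{\mathbf 1[Q_j\mid w]}\bigr),
\end{equation}
which is nonzero if and only if $x=y$.

For the second computation, let $\cS=(2^{[\nu]})^{k-1}$, whose size $M=2^{\nu(k-1)}$ is even. Let $\mathsf h$ be the binary entropy function. For $i\in\{0,1\}$, let $\kappa_i$ be the mean of $\mathsf h(|A|/M)$ over all $A\subset\cS$ with $|A|\equiv i\pmod2$, and put $\kappa=(\kappa_1-\kappa_0)/2$. On $(0,1)$ we have
\[
\mathsf h^{(M)}(z)=-(M-2)!\,\bigl(z^{1-M}+(1-z)^{1-M}\bigr)/\ln2\le-(M-2)!\,2^M.
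\]
The mean value theorem for finite differences now gives
\begin{equation}\label{eq:kappa}
\kappa=-2^{-M}\sum_{i=0}^M(-1)^i\binom Mi\mathsf h(i/M)\ge\frac{(M-2)!}{M^M}\ge\frac{e^{-M}}{M^2}.
\end{equation}

\begin{construction}\label{con}
Let $\eps=\kappa(2k)^{-k}/8k^3$. The variable $\pi$ consists of the following independent choices. Each vertex $v$ gets a \emph{type}, which is $k$ with probability $\eps$ and otherwise uniform in $[k-1]$, and a uniform string $x_v\in\{0,1\}^b$. We also choose a uniform $\FF_2$-linear map $\phi\colon\mathbb K\to\FF_2$ and a uniform function $\mu\colon\cS\to\FF_2$ whose values sum to zero.

A $k$-set is \emph{aligned} if it has one vertex $v_i$ of each type $i$. Its \emph{apex} is then $v_k$ and its \emph{index} is $(x_{v_1},\dots,x_{v_{k-1}})$. Let $\cD_v$ be the set of indices of the aligned edges that have $v$ as both apex and last vertex.

Independently of $\pi$, choose $g_1,\dots,g_{k-1}\in\Gamma$, $S=(S_1,\dots,S_{k-1})\in\cS$, and $w_1,\dots,w_{k-1}\in\FF_2$ uniformly. If $v$ has type $i<k$, put $W_v=(g_i-\alpha(x_v,S_i),\,w_i)$. If $v$ has type $k$, let $W_v$ be the bit
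\[
W_v=\phi\Bigl(\sum_{y\in\cD_v}\prod_{i<k}\chi_{y_i}(g_i)\Bigr)+\mu(S)+\sum_{i<k}w_i.
\]
\end{construction}

\begin{proof}[Proof of Lemma~\ref{lm:gap}]
We use Construction~\ref{con}. Let $\Theta_0$ be the value that $H(W_e\mid\pi)$ would have if all the sets $\cD_v$ were replaced by the empty set. It is the same for all $k$-sets $e$. We fix all types and strings and examine the effect of the sets $\cD_v$ on the entropy, averaged over $\phi$ and $\mu$.

If $e$ has no vertex of type $k$, there is no effect. If it has exactly one and is not aligned, then some type $i<k$ is missing. In that case $w_i$ makes the bit uniform and independent of the rest of $W_e$, so again there is no effect. If $e$ has two or more vertices of type $k$, the entropy changes by at most $k$. This last case has probability at most $k^2\eps^2$.

Suppose that $e$ is aligned, with apex $v$ and index $x$. The other vertices reveal the $w_i$ and the elements $\bar g_i=g_i-\alpha(x_i,S_i)$, which together are uniform and independent of $S$. Given these, $W_v$ equals $\psi(S)+\mu(S)$ up to a known constant, where
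\[
\psi(S)=\phi\Bigl(\sum_{y\in\cD_v}\prod_{i<k}\chi_{y_i}\bigl(\bar g_i+\alpha(x_i,S_i)\bigr)\Bigr).
\]
By~\eqref{eq:code}, $\sum_{S\in\cS}\psi(S)=\phi(c)$, where $c$ does not depend on $\phi$ and is nonzero precisely when $x\in\cD_v$. Given $\phi$, the function $\psi+\mu$ is uniform among the functions with this sum. So the conditional entropy of $W_v$ has mean $\kappa_0$ if $x\notin\cD_v$, and mean $\kappa_0+\kappa$ if $x\in\cD_v$. Altogether,
\[
\bigl|H(W_e\mid\pi)-\Theta_0-\kappa P_e\bigr|\le k^3\eps^2,
\]
where $P_e$ is the probability that $e$ is aligned and its index lies in $\cD_v$ for its apex $v$.

Let $\sigma\ge\eps(2k)^{-k}$ be the probability that $e$ is aligned with a prescribed apex. Note that $k^3\eps^2\le\kappa\sigma/8$. For an edge, taking the last vertex as apex shows that $P_e\ge\sigma$. Now let $e$ be an aligned non-edge with apex $v$. Each of the at most $kd$ edges contributing to $\cD_v$ differs from $e$ in the vertex of some type $i<k$. Given the types, it therefore has the same index as $e$ with probability at most $2^{-b}$. Hence $P_e\le k\sigma\cdot kd\,2^{-b}\le\sigma/4$ for non-edges.

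We take $\Theta=\Theta_0+3\kappa\sigma/8$, which leaves a gap of $\kappa\sigma/2$. Since $Q_j\le p_jb^{1/\nu}$ and $p_j=O(\nu^2)$, both $M$ and $\log\log|\Gamma|$ are at most $2^{O_k(\sqrt{\log b})}$. Together with~\eqref{eq:kappa}, this gives $\gamma_0$ of the required form.
\end{proof}

Next we amplify the gap by repetition and hashing, a standard device from~\cite{HILL}.

\begin{lemma}\label{lm:labels}
For every integer $\lambda\ge\log t$ there are an integer $n$ with $2^\lambda\le n\le2^{\gamma_1\lambda}$, a set $Z\subset[n]^k$ with $|Z|\le2^{-\lambda}n^k$, and random labels $m_v\in[n]$ for $v\in V(F)$, such that
\begin{enumerate}
\item[(i)] for every edge $e$, the tuple $m_e$ is within distance $2^{-\lambda}$ of uniform on $[n]^k$;
\item[(ii)] for every non-edge $e$, the tuple $m_e$ always lies in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda'=(3k+2)\lambda$ and take $L=\lceil16\gamma_0^4\lambda'\rceil$ independent copies of the variables from Lemma~\ref{lm:gap}. In each copy, the negative logarithm of the conditional probability of the observed value of $W_e$, given $\pi$, lies in $[0,\gamma_0]$ and has mean $H(W_e\mid\pi)$. By Hoeffding's inequality, the sum of these over the copies is within $L/4\gamma_0$ of its mean except with probability $2e^{-2\lambda'}$. So with probability at least $1/2$ this holds for all $k$-sets $e$ at once.

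Fix the copies of $\pi$ so that this event still has probability at least $1/2$, and condition on the event. Let $W'_v$ be the resulting list of the $L$ copies of $W_v$, and put $B=L(\Theta+1/2\gamma_0)$. For an edge $e$, each value of $W'_e$ has probability at most $2^{-B-\lambda'}$. For a non-edge, $W'_e$ takes at most $2^{B-\lambda'-k}$ values.

Let $\beta=\lceil B\rceil+k\lambda'$ and identify $V(F)$ with a subset of $\FF_{2^\beta}$. Take an independent uniform polynomial $P$ of degree at most $k-2$ over this field, and put $U_v=(v,W'_v,P(v))$. Let $n=2^{\lfloor(B+(k-1)\beta)/k\rfloor}$, so that $2^\lambda\le n\le2^{\beta-\lambda'}$ and $\log n=O_k(\gamma_0^5\lambda)$. Any $k-1$ values of $P$ are independent and uniform, and they determine $P$. Hence, for a nonempty subset $A$ of an edge, each value of $U_A$ has probability at most $2^{-\lambda'}n^{-|A|}$. For a non-edge $e$, the variable $U_e$ takes at most $2^{-\lambda'}n^k$ values.

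Put $m_v=\zeta(U_v)$, where $\zeta$ is a uniformly random function into $[n]$. For an edge $e$, consider two independent samples of $U_e$ and the set $A\subset e$ on which they agree. This gives
\[
\EX_\zeta\sum_{a\in[n]^k}\PR(m_e=a\mid\zeta)^2\le n^{-k}+\sum_{\emptyset\ne A\subset e}2^{-\lambda'}n^{-|A|}n^{|A|-k}\le n^{-k}\bigl(1+2^{k-\lambda'}\bigr).
\]
By Cauchy--Schwarz, the expected distance of $m_e$ from uniform is at most $2^{(k-\lambda')/2}$. Since $t^k2^{(k-\lambda')/2}\le2^{-\lambda}$, some $\zeta$ satisfies~(i). Fix it, and let $Z$ be the set of all possible values of $m_e$ for non-edges $e$. Then $|Z|\le t^k2^{-\lambda'}n^k\le2^{-\lambda}n^k$.
\end{proof}

Our last lemma says that a coloring only notices the distribution of the labels on single edges. Let $\Xi=[n]\times[s]$. We call its elements \emph{points}, and the first coordinate of a point is its \emph{label}. Let $\xi\colon\Xi\to[n]$ be a uniformly random map. Let $f\colon[n]^k\to\Sigma$ be a random function, which may depend on $\xi$ in any way. For $x\in\Xi^k$ we abbreviate $f(\xi(x_1),\dots,\xi(x_k))$ to $f(x)$. All points below are chosen independently of $(\xi,f)$.

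\begin{lemma}\label{lm:transfer}
For every $k\ge0$ there is $A_k$ such that the following holds for every integer $T\ge2$. Let $\cH$ be a $k$-graph on $[N]$, and suppose that $N\le T$, $\log|\Sigma|\le T$, and $s\ge T^{A_k}$. Let $(a_1,\dots,a_N)$ be random labels such that $a_e$ is within distance $T^{-A_k}$ of uniform for every $e\in\cH$. Let $x_i=(a_i,j_i)$, where the $j_i$ are uniform in $[s]$ and independent of each other and of the labels. Let $y_1,\dots,y_N$ be independent uniform points. Then the distance between $(f(x_e))_{e\in\cH}$ and $(f(y_e))_{e\in\cH}$ is at most $1/T$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Put
\[
\delta=T^{-k-2}/100\qquad\text{and}\qquad b=\lceil kT^2(3kT/\delta)^{k-1}/\delta\rceil.
\]
Call a quantity \emph{negligible} if it can be made smaller than any prescribed power of $1/T$ by taking $A_k$ large. We use the fact that if two variables on a set of size $2^w$ are at distance $\eta$, then their entropies differ by at most $\eta w+\mathsf h(\eta)$.

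The \emph{entries} on a list of points are the values of $f$ on all $k$-tuples from the list, with repetitions allowed. Let $z_1,z_2,\dots$ be independent uniform points. For $x\in\Xi^k$, let $\partial_u(x)$ consist of the entries on the list $(x,z_1,\dots,z_u)$ that do not use all $k$ points of $x$. Put $h(u)=H(f(y)\mid\partial_u(y))$ for a uniform $y\in\Xi^k$. As $h$ is non-increasing with values in $[0,T]$, we can fix $u\le kbT/\delta$ with $h(u)-h(u+kb)\le\delta$. Write $\partial=\partial_u$.

A \emph{box} $B$ consists of $k$ lists of $b$ points each, and $x\in B$ means that $x$ is one of its $b^k$ transversals. Put $f(B)=(f(x))_{x\in B}$ and $\partial(B)=(\partial(x))_{x\in B}$. A random list is \emph{free} if its points are independent and uniform. It is \emph{tied} if its points have a common label and independent uniform second coordinates.

\begin{claim}\label{cl:box}
If the lists of $B$ are tied, and the $k$-tuple of their labels is within distance $T^{-A_k}$ of uniform, then $H(f(B)\mid\partial(B))\ge b^k(h(u)-2\delta)$.
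\end{claim}

\begin{proof}
First let the lists be free and independent, and fix $x\in B$. The variables in $\partial(B)$, and the values $f(x')$ for $x'\ne x$, are entries that do not use all points of $x$. The other points of $B$ can play the role of $z_{u+1},z_{u+2},\dots$. So the chain rule gives
\[
H(f(B)\mid\partial(B))\ge b^kh(u+kb)\ge b^k(h(u)-\delta).
\]
The pair $(f(B),\partial(B))$ is described by at most $w=T(u+kb)^k$ bits, and $w$ is at most a fixed power of $T$. It therefore suffices to show that its law changes negligibly when the lists become tied. We may assume that their labels are exactly uniform and independent, and change one list $\mathbf p=(p_1,\dots,p_b)$ at a time.

For $v\in[n]$, let $\Psi(v)$ record what $f(x)$ and $\partial(x)$ would be, for all transversals $x$ through a point of $\mathbf p$, if $\xi$ mapped that point to $v$. The function $\Psi$ depends only on $\xi$, $f$, the $z_i$, and the other lists, and $H(\Psi)\le nw$. The pair $(f(B),\partial(B))$ is determined by $\Psi$ and $\xi(\mathbf p)$.

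Whether $\mathbf p$ is free or tied, its points are distinct except with probability $b^2/s$. Conditioned on this, each point of $\Xi$ occurs in $\mathbf p$ with probability $b/ns$. The values of $\xi$ are independent and uniform, so Shearer's inequality~\cite{CGFS}, applied conditionally on $\Psi$, gives
\[
I(\xi(\mathbf p);\Psi\mid\mathbf p)\le\frac b{ns}\,I(\xi;\Psi)\le\frac{bw}s.
\]
By Pinsker's inequality, in both cases $(\xi(\mathbf p),\Psi)$ is at negligible distance from the pair formed by $\Psi$ and an independent uniform element of $[n]^b$.
\end{proof}

Define a random function $\tau$ on $[n]^{k-1}$ by letting $\tau(v_1,\dots,v_{k-1})$ be the table of values of $f$ on all $k$-tuples from the list $(v_1,\dots,v_{k-1},\xi(z_1),\dots,\xi(z_u))$. Let $\cT(x)=(\tau(x_A))_A$, where $A$ ranges over the $(k-1)$-subsets of edges of $\cH$. Note that $\cT(x)$ determines $\partial(x_e)$ for every $e\in\cH$.

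\begin{claim}\label{cl:rest}
For every $e\in\cH$, the entropy of $f(x_e)$ given $\cT(x)$ and $(f(x_{e'}))_{e'\ne e}$ is at least $h(u)-3\delta$.
\end{claim}

\begin{proof}
Let $B$ be a box of tied lists with labels $a_e$ and fresh second coordinates. Consider the list formed by $B$, by $z_1,\dots,z_u$, and by the $x_i$ with $i\notin e$. Let $E$ consist of the entries on this list that use at least one of these $x_i$. By the choice of $b$,
\[
H(E)\le kNT(u+kb+N)^{k-1}\le\delta b^k.
\]
Replacing $x_e$ by any transversal of $B$ does not change the joint law of the variables in the claim. After the replacement, the variables on which we condition are functions of $\partial(B)$ and $E$. Summing over transversals, we see that $b^k$ times the entropy in question is at least
\[
H(f(B)\mid\partial(B),E)\ge H(f(B)\mid\partial(B))-H(E).
\]
Claim~\ref{cl:box} completes the proof.
\end{proof}

Let $P_e$ be the conditional law of $f(x_e)$ given $\partial(x_e)$. Let $P$ be the conditional law of $f(y)$ given $\partial(y)$ for uniform $y\in\Xi^k$, defined arbitrarily on values of probability zero. The distance between $(f(x_e),\partial(x_e))$ and $(f(y),\partial(y))$ is at most $T^{-A_k}$. Hence $H(f(x_e)\mid\partial(x_e))\le h(u)+\delta$. Also, the expected distance between $P_e(\cdot\mid\partial(x_e))$ and $P(\cdot\mid\partial(x_e))$ is at most $2T^{-A_k}$.

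Consider the conditional law of $(f(x_e))_e$ given $\cT(x)$. By Claim~\ref{cl:rest}, its expected relative entropy with respect to $\prod_eP_e(\cdot\mid\partial(x_e))$ is
\[
\sum_eH(f(x_e)\mid\partial(x_e))-H\bigl((f(x_e))_e\mid\cT(x)\bigr)\le4\delta N^k\le(5T)^{-2}.
\]
So $(f(x_e))_e$ is within distance $1/3T$ of the array obtained from $\cT(x)$ by sampling each entry independently from $P(\cdot\mid\partial(x_e))$. The same holds for the points $y_i$, which are a special case of the $x_i$.

Finally, the values of $\tau$ have at most $T(u+k)^k$ bits, and the labels are close to uniform on every $(k-1)$-subset of an edge. We apply the induction hypothesis to $\tau$, with a suitable fixed power of $T$ in place of $T$. It shows that $\cT(x)$ and $\cT(y)$ are within distance $1/3T$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $N=t^2R$, $T=R^{k+3}$, and $s=T^A$, where $A\ge A_k$ is an integer that is large in terms of $k$. Apply Lemma~\ref{lm:labels} with $\lambda=\lceil(k+1)\log s\rceil$ to obtain $n$, $Z$, and $(m_v)$. Then $s\le n\le R^{O_k(\gamma_1)}$, so it suffices to show that $\rind(F;q)\le n$.

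Choose $\xi\colon\Xi\to[n]$ uniformly at random. Let $G$ be the $k$-graph on $[n]$ whose non-edges are the $k$-sets $\{\xi(x_1),\dots,\xi(x_k)\}$ for which the tuple of labels of $x_1,\dots,x_k$ lies in $Z$. There are at most $s^k|Z|\le n^k/s$ non-edges. Suppose that, for every $\xi$, the hypergraph $G$ has a $q$-coloring with no induced monochromatic $F$. Let $f(v_1,\dots,v_k)$ be the color of $\{v_1,\dots,v_k\}$ if this is an edge of $G$, and $0$ otherwise. By~\eqref{eq:basic}, both $N$ and $\log(q+1)$ are at most $T$.

First take independent uniform points $y_1,\dots,y_N$. Given $\xi$, their images are independent and have a common law. By a variance computation, the expected distance of this law from uniform is at most $s^{-1/2}$. So for each $k$-set $e\subset[N]$,
\[
\PR(f(y_e)=0)\le ks^{-1/2}+k^2/n+k!/s.
\]
With probability at least $0.9$, the values $f(y_e)$ thus form a $q$-coloring of $K_N^{(k)}$.

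Let $\psi\colon[N]\to V(F)$ be a uniformly random map. Call an injection $\varphi\colon V(F)\to[N]$ a \emph{match} if $\psi\circ\varphi$ is the identity and the images of all edges of $F$ have the same nonzero color. We claim that every $q$-coloring of $K_N^{(k)}$ has a match with probability at least $1/e$. To see this, choose a monochromatic embedding $\varphi$ inside a uniformly random $R$-set, and let $X=t^t\,\PR(\psi\circ\varphi=\mathrm{id}\mid\psi)$. Any given set of $j$ vertices lies in the image of $\varphi$ with probability at most $(R/N)^j$. Hence
\[
\EX X=1\qquad\text{and}\qquad\EX X^2\le\sum_{j=0}^t\binom tj\Bigl(\frac{tR}N\Bigr)^j\le e,
\]
which proves the claim. We can therefore fix $\psi$ so that the array $(f(y_e))_e$ has a match with probability at least $0.3$.

Let $\cH$ consist of the $k$-subsets of $[N]$ that $\psi$ maps onto edges of $F$. The existence of a match depends only on the entries indexed by $\cH$. Apply Lemma~\ref{lm:transfer} with the labels $a_i=m_{\psi(i)}$, as we may by Lemma~\ref{lm:labels}(i). It shows that $(f(x_e))_{e\in\cH}$ has a match with probability at least $0.3-1/T$. The vertices $\xi(x_i)$ are distinct except with probability $N^2(1/s+1/n)$. So there is an outcome in which they are distinct and a match $\varphi$ exists.

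In this outcome, $v\mapsto\xi(x_{\varphi(v)})$ embeds $F$ monochromatically in $G$. The point $x_{\varphi(v)}$ has label $m_v$, so by Lemma~\ref{lm:labels}(ii) every non-edge of $F$ is mapped to a non-edge of $G$. The copy is therefore induced, a contradiction.
\end{proof}

\section{Concluding remarks}

It remains open whether $\rind(F;q)\le r(F;q)^{C_k}$ for every $k$-graph $F$. Theorem~\ref{thm:main} gives a polynomial bound whenever $d\log(2/\rho)=O(\log R)$, and Theorem~\ref{thm:sparse} gives one whenever $d$ is bounded. The only superpolynomial loss in the proof of Theorem~\ref{thm:sparse} comes from Lemma~\ref{lm:labels}. A version of that lemma with $\log n=O_k(\lambda+d)$ would settle the question. Recent work on private simultaneous messages~\cite{PSM} may help to lower $\gamma$, but we have not pursued this.

We also do not know the best exponent of $R$ in Theorem~\ref{thm:main}. Our argument gives $3$ for graphs and $2k-1$ in general. We know of no example that rules out $1+o(1)$.

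\end{document}
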